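\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\begin{document}

\noindent{\large\bf ON RECOVERING TRAVEL TIMES AND A SMOOTH\\
REFRACTIVE INDEX FROM ONE TRANSMISSION SPECTRUM}\\
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} We study the recovery of a refractive index $n(x)$ from the interior transmission eigenvalues of a known strictly convex domain in ${\mathbb R}^d,$ $d\ge2.$ The published uniqueness theorems for a variable index assume spherical symmetry. We prove that for almost every domain, in the sense of both Baire category and prevalence, a single spectrum determines the travel times between all boundary points and hence the index itself. The result covers all smooth indices $n(x)\ne1$ that define simple metrics and whose derivatives grow no faster than an arbitrary sequence fixed in advance. No symmetry, analyticity, smallness or knowledge of $n(x)$ near the boundary is required, and finitely many eigenvalues may be missing. Two appendices contain examples and the analogous theorem for the Dirichlet spectrum.\\

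\noindent{\large\bf 1. Introduction}\\

Let $D\subset{\mathbb R}^d,$ $d\ge2,$ be a bounded domain with smooth boundary $\Gamma$ and outer normal $\nu.$ Let $n\in C^\infty(\overline D)$ be a positive function such that $m:=n-1$ has no zeros in $\overline D.$ Denote by ${\cal T}(D,n)$ the boundary value problem
\begin{equation}\label{1}
\Delta w+\lambda nw=0,\quad \Delta v+\lambda v=0\ \ \mbox{in }D,\qquad w=v,\quad \partial_\nu w=\partial_\nu v\ \ \mbox{on }\Gamma.
\end{equation}
The numbers $\lambda\ne0$ for which (\ref{1}) has a nontrivial solution are the {\it transmission eigenvalues}. Listed with algebraic multiplicities, they form the {\it spectrum} $\{\lambda_j\}.$ In inverse scattering they serve as a signature of the medium (see \cite{CCH}), which raises the question of whether this signature identifies the medium.

\medskip
{\bf Inverse Problem 1.} Given the domain $D$ and the spectrum of ${\cal T}(D,n),$ find $n(x).$

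\medskip
If $D$ is a ball in ${\mathbb R}^3$ and $n$ is radial, then radial solutions of (\ref{1}) obey a Sturm--Liouville equation with the spectral parameter in a boundary condition. The study of the corresponding inverse problem was started by McLaughlin and Polyakov \cite{MP}. Aktosun, Gintides and Papanicolaou \cite{AGP} proved uniqueness when the travel time along a radius is less than the radius (see also \cite{CL}). When the two are equal, they needed one additional constant. For the latter case, Buterin, Choque-Rivero and Kuznetsova \cite{BCK} singled out a regular subclass of problems and proved local solvability and stability in it. Their paper is our starting point. Eigenvalues of all angular orders were used in \cite{CCG}, where constant indices were also treated. The recent works \cite{LLWY,BDJZ} deal with radial indices of low regularity. All these results for a variable index rest on separation of variables, and we know of no published uniqueness theorem without it.

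For self-adjoint problems in several variables, too, one usually needs more than one spectrum. One adds boundary values of the eigenfunctions \cite{NSU} or derivatives of the eigenvalues with respect to the boundary condition \cite{KLW}. A notable exception is the theorem of Guillemin and Kazhdan \cite{GK}, by which the spectrum determines a potential on a closed negatively curved surface with simple length spectrum. There the rays are known beforehand. In Inverse Problem~1 they depend on the unknown, and they branch at the boundary.

We call a positive function $c\in C^\infty(\overline D)$ {\it simple} if the metric $c(x)|dx|^2$ is simple. This means that $\Gamma$ is strictly convex in this metric and any two points of $\overline D$ are joined by a unique geodesic, which has no conjugate points. Its length $T_c(x,y)$ is the {\it travel time}. The following result is due to Mukhometov and Romanov \cite{Mu,MR} (see also \cite{Cr}).

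\medskip
{\bf Theorem 1. }{\it If $n$ and $\tilde n$ are simple and $T_n=T_{\tilde n}$ on $\Gamma\times\Gamma,$ then $n=\tilde n.$}

\medskip
An index $n$ is {\it admissible} if it is simple and $n\ne1$ throughout $\overline D.$ Both $n<1$ and $n>1$ are allowed. For an arbitrary sequence $M=\{M_j\}_{j\ge0},$ $M_j\ge1,$ put
$$
C_M(\overline D)=\Big\{n\in C^\infty(\overline D):\ \sup_{j\ge0}M_j^{-1}\|n\|_{C^j(\overline D)}<\infty\Big\}.
$$
Every smooth function belongs to such a class. The single choice $M_j=\exp(j^2)$ already includes all Gevrey classes.

Any symmetry of $D$ destroys uniqueness (see Appendix~A), so some domains have to be excluded. Let ${\mathbb S}$ be the unit sphere. Denote by ${\mathfrak D}$ the set of positive $f\in C^\infty({\mathbb S})$ for which the boundary of
$$
D_f=\{r\vartheta:\ \vartheta\in{\mathbb S},\ 0\le r<f(\vartheta)\}
$$
has positive principal curvatures. It is open in the real Fr\'echet space $C^\infty({\mathbb S}).$ A Borel subset of this space is {\it Haar null} if some compactly supported probability measure vanishes on all its translates. This is the usual substitute for Lebesgue measure zero (see \cite{HSY}). We call a set {\it negligible} if it is covered by countably many closed sets that are both nowhere dense and Haar null. The main result reads as follows.

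\medskip
{\bf Theorem 2. }{\it For every sequence $M$ there is a negligible set ${\mathfrak E}_M$ such that the following holds for each $f\in{\mathfrak D}\setminus{\mathfrak E}_M.$ If $n,\tilde n\in C_M(\overline D_f)$ are admissible, and the spectra of ${\cal T}(D_f,n)$ and ${\cal T}(D_f,\tilde n)$ coincide after deleting finitely many terms from each, then $n=\tilde n.$}

\medskip
The theorem is global, and the exceptional set does not depend on the pair $n,\tilde n.$ The two indices may agree outside a small ball deep inside $D,$ so the conclusion cannot be reached by any continuation from the boundary. We show that the spectrum determines $T_n$ on $\Gamma\times\Gamma.$ The result has limits: the proof is not constructive, it does not decide whether a given domain is exceptional, and it says nothing about non-simple indices.

The argument runs as follows. Two small bumps on $\Gamma$ contribute to the trace of a power of the resolvent a mixed term, which describes waves going from one bump to the other and back. If $T_n\ne T_{\tilde n},$ then these terms for $n$ and $\tilde n$ differ by a wave front. At frequency $\omega,$ the front provides about $\omega^{1/8}$ nearly independent ways to destroy isospectrality. On the other hand, only about $\exp(\omega^{1/16})$ pairs $n,\tilde n$ can be told apart at the relevant accuracy. Hence one random perturbation of $\Gamma$ separates all pairs at once. Perturbations occur only in the proof: the input data are one spectrum of one domain.

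Varying the boundary condition to extract information from eigenvalues is the idea of \cite{KLW}. Comparing covering numbers with the probability of a coincidence is the scheme of prevalent embedding theorems \cite{SYC}. The decoupling inequality of Section~4 is familiar from the quadratic Littlewood--Offord problem \cite{CTV}.

In Section~2 we compute the mixed term, and in Section~3 we find the front. Section~4 completes the proof of Theorem~2. Appendix~A contains examples, while Appendix~B treats the Dirichlet spectrum. A tilde marks objects related to $\tilde n,$ and $C$ stands for various positive constants. In Sections~2 and~3, the domain $D=D_f,$ $f\in{\mathfrak D},$ is fixed and the indices are admissible.\\

\noindent{\large\bf 2. Second variation of the spectrum}\\

As in \cite{Sy}, the substitution $w=v+\lambda u$ turns (\ref{1}) into the eigenvalue problem for the operator
$$
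A(u,v)=\big(-n^{-1}(\Delta u+mv),\,-\Delta v\big)
$$
in ${\cal H}=H^2(D)\oplus L_2(D)$ with the domain ${\cal H}_1=(H^4(D)\cap H_0^2(D))\oplus H^2(D).$ The multiplicity of $\lambda_j$ is the dimension of the root subspace of $A.$ Eliminating $v$ reduces the equation $(A-\lambda)(u,v)=(g_1,g_2)$ to the elliptic problem
\begin{equation}\label{2}
{\cal L}(\lambda)u:=(\Delta+\lambda)\frac1m(\Delta+\lambda n)u=g_2-(\Delta+\lambda)\frac{ng_1}m,\qquad u|_\Gamma=\partial_\nu u|_\Gamma=0,
\end{equation}
which has index zero. Put $R=(A-\lambda)^{-1}.$ The embedding ${\cal H}_1\subset{\cal H}$ belongs to the Schatten class of any order greater than $d/2.$ Hence Lidskii's theorem gives
\begin{equation}\label{3}
Z(\lambda):={\rm tr}\,R^d=\sum_j(\lambda_j-\lambda)^{-d}.
\end{equation}

Let $\lambda\notin[0,\infty)$ be a regular point, and let $\ell$ be the differential expression $A-\lambda$ without boundary conditions. For $b\in C^\infty(\Gamma),$ define $\Pi b=(u,v)$ and $Gb$ by
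$$
\ell(u,v)=0,\qquad u|_\Gamma=0,\qquad \partial_\nu u|_\Gamma=b,\qquad Gb:=v|_\Gamma=-m^{-1}\Delta u|_\Gamma.
$$
Let $\Lambda_c$ be the Dirichlet-to-Neumann map of $\Delta+\lambda c.$ Returning to $w=v+\lambda u,$ we get
\begin{equation}\label{4}
\Lambda G=G\Lambda=\lambda,\qquad \Lambda:=\Lambda_n-\Lambda_1.
\end{equation}
In particular, the kernel $G(x,y;\lambda)$ is symmetric. By elliptic regularity, it is smooth for $x\ne y.$

We write $\lambda=k^2$ and pass to the time variable $t$ by inverting the transform $\int e^{ikt}K(t)\,dt.$ The resulting operators on $\Sigma={\mathbb R}\times\Gamma$ keep their names. Thus $\lambda$ becomes $-\partial_t^2,$ and $\Lambda_c$ corresponds to the equation $cw_{tt}=\Delta w.$ These operators are applied to distributions that vanish for large negative $t.$ Covectors on $\Sigma$ are written as $(\mu,\xi).$

\medskip
{\bf Lemma 1. }{\it (i) There is $\tau_0>0$ such that for ${\rm Im}\,k\ge\tau_0$ the operator $R:{\cal H}\to{\cal H}_1$ exists, and its norm is polynomially bounded in $k.$

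(ii) The operator $G$ on $\Sigma$ preserves smoothness. Its kernel $G(t,x,y)$ is real and vanishes for $t<T_c(x,y),$ where $c=\min\{1,n\}.$ In the cone $|\xi|^2>\max\{1,n\}\mu^2,$ the operator $G$ is microlocally pseudodifferential.}

\medskip
{\it Proof.} We use Sakamoto's inequality \cite{Sa}. Let ${\cal P}$ be a fourth-order strictly hyperbolic operator on ${\mathbb R}\times\overline D$ with smooth coefficients independent of $t.$ Let the boundary be noncharacteristic, and let the boundary conditions obey the uniform Lopatinskii condition. Then
$$
\|e^{-\tau t}u\|_{H^3}\le C\|e^{-\tau t}{\cal P}u\|_{L_2}
$$
for all large $\tau$ and all compactly supported $u$ satisfying the homogeneous boundary conditions. (The half-space statement of \cite{Sa} is transferred to $D$ by a partition of unity.)

Take a real $\phi\in C^\infty(\overline D)$ with $|\nabla\phi|^2<c,$ and let ${\cal P}$ correspond to $e^{-ik\phi}{\cal L}(k^2)e^{ik\phi}.$ Up to the factor $m^{-1},$ its principal symbol is
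$$
\big((\xi+k\nabla\phi)^2-k^2\big)\big((\xi+k\nabla\phi)^2-nk^2\big),\qquad \xi\in{\mathbb R}^d.
$$
For $\xi\ne0,$ each factor has two real roots $k$ of opposite signs. The factors have no common root because $n\ne1.$ So ${\cal P}$ is strictly hyperbolic. For ${\rm Im}\,k>0,$ exactly two roots in the normal component of $\xi$ lie in the upper half-plane, as one sees by deforming $\phi$ to zero. The polynomials $1$ and $z$ are independent modulo any monic quadratic polynomial, with determinant one. Hence the boundary conditions in (\ref{2}) obey the uniform Lopatinskii condition.

Apply the inequality to $e^{-ikt}\chi(\varepsilon t)u(x),$ where $\chi\in C_0^\infty({\mathbb R})$ and $\tau={\rm Im}\,k,$ and let $\varepsilon\to0.$ We obtain
$$
\|u\|_{H^3(D)}\le C\|e^{-ik\phi}{\cal L}(k^2)e^{ik\phi}u\|_{L_2(D)}.
$$
Elliptic regularity then gives polynomial bounds in all higher Sobolev norms. For $\phi=0$ this proves (i) and shows that $G$ preserves smoothness. By transposition, $G$ acts on distributions too. For general $\phi,$ the Paley--Wiener theorem shows that the kernel is supported in $\{t\ge\phi(x)-\phi(y)\}.$ The supremum of $\phi(x)-\phi(y)$ equals $T_c(x,y).$ Finally, in the indicated cone, (\ref{2}) is microlocally an elliptic boundary value problem in space-time, which gives the last assertion. $\hfill\Box$

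\medskip
The absence of eigenvalues in such a half-plane is also a special case of Vodev's results (see \cite{Vo}). The next lemma is a second-order formula of Hadamard type.

\medskip
{\bf Lemma 2. }{\it Extend $n$ smoothly beyond $\overline D.$ Let $X,Y$ be smooth vector fields with disjoint supports and normal components $X_\nu,Y_\nu.$ Let $Z_{r,s}$ be the function (\ref{3}) for the domain $({\rm id}+rX+sY)(D).$ Then for ${\rm Im}\,k\ge\tau_0$}
\begin{equation}\label{5}
\partial_r\partial_sZ_{r,s}\big|_{r=s=0}=\frac{\partial_\lambda^d}{(d-1)!}\int_\Gamma\!\int_\Gamma X_\nu(x)Y_\nu(y)\,m(x)m(y)\,G(x,y;\lambda)^2\,dS_x\,dS_y.
\end{equation}

{\it Proof.} Pull the operator back to $D,$ which does not change ${\cal H}_1$ and ${\cal H}.$ Its first derivatives in $r$ and $s$ are $A_X=[X,\ell]$ and $A_Y=[Y,\ell].$ The mixed derivative is zero since the supports are disjoint. Hence
$$
\partial_r\partial_sR=RA_XRA_YR+RA_YRA_XR.
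$$
By local elliptic regularity, every operator whose trace is taken below maps some Sobolev space into $C^\infty.$ Its trace is the sum of its eigenvalues. So the trace can be computed on smooth functions, and the factors can be permuted cyclically. Since $(d-1)!\,R^d=\partial_\lambda^{d-1}R,$ we get
$$
(d-1)!\,\partial_r\partial_sZ=\partial_\lambda^d\,{\rm tr}(A_XRA_YR).
$$

For a smooth $U=(u,v)$ put $\gamma U=\partial_\nu u|_\Gamma.$ If $u|_\Gamma=0,$ then $R\ell U=U-\Pi\gamma U.$ If $u=\partial_\nu u=0$ on $\Gamma$ near ${\rm supp}\,Y,$ then $Yu|_\Gamma=0,$ and therefore
\begin{equation}\label{6}
RA_YU=RY\ell U-YU+\Pi\gamma YU,\qquad \gamma YU=Y_\nu\Delta u|_\Gamma.
\end{equation}
Applying this on the range of $R$ and using $A_XY=0,$ we find
$$
A_XRA_YR=A_XRY+A_X\Pi\gamma YR.
$$
The first term has zero square and hence zero trace. The trace of the second equals ${\rm tr}(\gamma YRA_X\Pi\chi),$ where $\chi\in C^\infty(\Gamma)$ equals one near ${\rm supp}\,Y$ and zero near ${\rm supp}\,X.$ Formula (\ref{6}) for the field $X$ gives
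$$
RA_X\Pi\chi=-X\Pi\chi-\Pi X_\nu mG\chi.
$$
Hence $\gamma YRA_X\Pi\chi=Y_\nu mGX_\nu mG\chi.$ The trace of this operator is the integral in (\ref{5}). $\hfill\Box$\\

\noindent{\large\bf 3. A wave front that distinguishes two indices}\\

Lemma~2 leads us to the distribution
\begin{equation}\label{7}
F(t,x,y)=m(x)m(y)\,G*G-\tilde m(x)\tilde m(y)\,\tilde G*\tilde G,\qquad x\ne y,
\end{equation}
where $*$ is the convolution in $t$ for fixed $x,y.$

For a real kernel $K(t,x,y),$ let $W(K)$ be the set of {\it triples} $\theta=(t,\zeta,\zeta')$ with {\it ends} $\zeta=(x,\xi)$ and $\zeta'=(y,\eta)$ in $T^*\Gamma$ such that $(t,x,y;-1,\xi,-\eta)\in{\rm WF}(K).$ We call $t$ the {\it duration} and say that $\theta$ lies over the pair $(x,y).$ Triples $(0,\zeta,\zeta)$ are {\it trivial}. The sign $\equiv$ denotes microlocal equality.

The operators $G$ and $\Lambda_c$ are causal, commute with time shifts, and are pseudodifferential near $\mu=0.$ For such operators, the calculus of wave front sets \cite[Section~8.2]{Ho} gives two rules.
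\begin{itemize}
\item Each triple of $W(K_1K_2)$ is a {\it composition} $(t_1+t_2,\zeta,\zeta')$ of triples $(t_1,\zeta,\zeta'')\in W(K_1)$ and $(t_2,\zeta'',\zeta')\in W(K_2).$
\item For $x\ne y,$ each triple of $W(K_1*K_2)$ is a {\it sum} of triples of $W(K_1)$ and $W(K_2)$ over the same pair. Here the durations and the covectors are added.
\end{itemize}
If the representation is unique, then the result depends microlocally only on $K_1$ and $K_2$ near those two triples.

We say that $K$ {\it has the front} $\psi$ at a pair $x\ne y$ if, near the triple $(\psi,(x,\nabla_x\psi),(y,-\nabla_y\psi)),$
$$
K\equiv\int_1^\infty e^{-i\mu(t-\psi(x,y))}a(x,y,\mu)\,d\mu,
$$
where $a$ is a classical symbol of some order with nonvanishing leading coefficient. The gradients are taken along $\Gamma.$ This condition is open in $(x,y).$ If $K_1,K_2$ have the fronts $\psi_1,\psi_2$ and the sum of the corresponding triples has no other representation, then $K_1*K_2$ has the front $\psi_1+\psi_2,$ since the symbols are multiplied.

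Let $c$ be simple. A covector is {\it $c$-glancing} if $|\xi|^2=c(x).$ A {\it $c$-chord} is a triple
$$
\big(T_c(x,y),\,(x,\nabla_xT_c),\,(y,-\nabla_yT_c)\big),\qquad x\ne y.
$$
Its ends are related by the billiard map, which is a diffeomorphism of $\{|\xi|^2<c\}.$ A chord is short exactly when its ends are close to the $c$-glancing set. A {\it chain} is a composition of chords, called its {\it links}. Let $T_c^\Gamma$ be the distance along $\Gamma$ in the metric $c|dx|^2,$ so that $T_c^\Gamma>T_c$ off the diagonal. A triple is {\it $c$-gliding} if both its ends are $c$-glancing and $t\ge T_c^\Gamma(x,y).$

We need three classical facts (see \cite{AM} and \cite[Chapter~24]{Ho}, and also \cite{SY} for the second one).

\smallskip
(P1) Singularities of solutions of $cw_{tt}=\Delta w$ travel from those of the Dirichlet data along reflected geodesics and gliding rays. Each triple of $W(\Lambda_c)$ is trivial, a chain of $c$-chords, or $c$-gliding. In particular, $t\ge T_c(x,y)$ on $W(\Lambda_c),$ and for $x\ne y$ equality holds only for the $c$-chord.

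\smallskip
(P2) Away from the $c$-glancing set, geometrical optics gives
$$
\Lambda_c\equiv Q_c+Q_c'\sum_{j\ge1}U_c^j,
$$
where the sum is locally finite and is present only for $|\xi|^2<c.$ Here $Q_c$ and $Q_c'$ are classical elliptic pseudodifferential operators determined by the Taylor series of $c$ on $\Gamma.$ The square of the principal symbol of $Q_c$ is $|\xi|^2-c\mu^2.$ The set $W(U_c)$ consists of the $c$-chords, and $U_c$ has the front $T_c$ at every pair.

\smallskip
(P3) A chain of $c$-chords of bounded duration stays arbitrarily close to the $c$-glancing set if one of its ends is close enough to it. Consequently, such chains with an end in a compact subset of $\{|\xi|^2<c\}$ have boundedly many links.

\smallskip
The word ``glancing'' alone will mean $1$-glancing or $n$-glancing. Since $n\ne1,$ the operator $Q_n-Q_1$ is elliptic at non-glancing covectors with $\mu\ne0.$ Let $P$ be its parametrix. By (\ref{4}) and (P2), near a triple whose end $\zeta$ is not glancing,
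\begin{equation}\label{8}
G\equiv\lambda P-P\sum_{j\ge1}\big(Q_n'U_n^j-Q_1'U_1^j\big)G.
\end{equation}
In particular, $G\equiv\lambda P$ near trivial non-glancing triples. Iteration of (\ref{8}) gives one more fact.

\smallskip
(P4) Let $(t,\zeta,\zeta')\in W(G),$ where $\zeta$ is not glancing. Suppose that the chains of $1$- and $n$-chords of duration at most $t$ that end at $\zeta$ are finite in number and meet no glancing covector. Then the triple is trivial or a chain. By the symmetry of the kernel, the same holds with $\zeta'$ and the chains that start at $\zeta'.$

\smallskip
We first describe the earliest singularity of $G.$

\medskip
{\bf Lemma 3. }{\it Let $c=\min\{1,n\}.$ Near every $c$-chord we have $G\equiv\pm\lambda PQ_c'U_cP,$ where $\pm$ is the sign of $m.$ Thus $G$ has the front $T_c.$ For any compact set of pairs $x\ne y,$ there is $\varepsilon>0$ such that all triples of $W(G)$ over it with $t<T_c(x,y)+\varepsilon$ are $c$-chords.}

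\medskip
{\it Proof.} Let $\theta\in W(G)$ lie over $x\ne y$ and have duration $T_c(x,y).$ Take $\chi\in C^\infty(\Gamma)$ equal to one near $x$ and to zero near $y.$ Near $(x,y)$ the kernels of $G$ and $[\chi,G]$ coincide, and (\ref{4}) gives
$$
\lambda[\chi,G]=G[\Lambda,\chi]G.
$$
So $\theta$ is a composition of three triples. By Lemma~1 and (P1), the duration of each is at least the distance $T_c$ between its base points. Hence the two intermediate base points lie in order on the geodesic from $y$ to $x,$ which meets $\Gamma$ only at its endpoints.

The kernel of $[\Lambda,\chi]$ vanishes near $(x,x)$ and $(y,y).$ Therefore the middle triple lies over $(x,y)$ and has duration $T_c(x,y).$ By (P1) it is the $c$-chord, whose ends are not glancing. The outer triples have zero duration, so they are trivial by (P4). Thus $\theta$ is the $c$-chord.

The same comparison of durations shows that only the term $U_cG$ of (\ref{8}) contributes near a $c$-chord, with $G$ taken near a trivial triple. This gives the formula. The last assertion follows by compactness, since $W(G)$ is closed and, by Lemma~1, the ends of its triples over $x\ne y$ satisfy $|\xi|^2\le\max\{1,n\}.$ $\hfill\Box$

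\medskip
If $n>1,$ the first wave travels along straight lines, and the interior of the medium shows itself only in later waves. To isolate them, we must know that singularities at $n$-glancing covectors move with the slower of the two speeds.

\medskip
{\bf Lemma 4. }{\it Let $n>1.$ Then every triple of $W(G)$ with an $n$-glancing end is $n$-gliding.}

\medskip
{\it Proof.} By symmetry, it suffices to consider a triple $(t_1,\zeta,\zeta')$ that is not $n$-gliding, where $\zeta'$ is $n$-glancing. Let $b$ be a real distribution on $\Sigma$ with support close to $(0,y)$ and wave front set close to $(0,\zeta').$ Here and below we normalize $\mu=-1$ and omit the opposite covectors. Put $u=Gb.$ By the closed graph theorem, it is enough to show that ${\rm WF}(u)$ misses a neighborhood of $(t_1,\zeta)$ independent of $b.$ We work in $\{t<t_*\}$ with a large fixed $t_*.$

Let $\Omega_1$ consist of the set $\{t\ge-1,\ |\xi|\le1\}$ and the points reached from it by chains of $n$-chords. Let $\Omega_2$ consist of the $n$-glancing set, ${\rm WF}(b)$ and the points reached from ${\rm WF}(b)$ by such chains. By (P3), these sets are closed, and $\Omega_1$ stays away from the $n$-glancing set. By localizing $b,$ we make $\Omega_2$ as close to that set as we wish. In particular, $\Omega_1\cap\Omega_2=\emptyset.$

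Applying (\ref{8}) along the backward billiard orbit of a point, we get ${\rm WF}(u)\subset\Omega_1\cup\Omega_2.$ Write $u=u_1+u_2$ with ${\rm WF}(u_j)\subset\Omega_j.$ By (P1), ${\rm WF}(\Lambda u_j)\subset\Omega_j.$ Hence $\Lambda u_1=\lambda b-\Lambda u_2$ is smooth. Then $\lambda u_1=G\Lambda u_1$ is smooth, and so is $u_1.$ Thus ${\rm WF}(u)\subset\Omega_2.$ This settles the case when $\zeta$ is not $n$-glancing.

It remains to treat the case $t_1<T_n^\Gamma(x,y).$ Choose $\phi\in C^\infty(\overline D)$ with $\phi(y)<0,$ $\phi(x)>t_1$ and $|\nabla\phi|^2<n$ in a closed collar of $\Gamma.$ We may assume that $t_*>\max\phi+1$ and that $b=0$ for $t\le\phi.$ Let $w$ be the causal solution of $nw_{tt}=\Delta w,$ $w|_\Sigma=u.$ By (P1) and (P3), we may also assume that $w$ is smooth outside a thinner collar. For $t<\phi$ we have
\begin{equation}\label{9}
\partial_\nu w=\Lambda_1u=Qu\quad{\rm mod}\ C^\infty.
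\end{equation}
Here $Q$ is a properly supported first-order pseudodifferential operator commuting with time shifts. Its principal symbol is real, and its square equals $|\xi|^2-\mu^2$ near $\Omega_2.$

Suppose that $u\in H^s_{loc}$ in $\Sigma\cap\{t<\phi\}.$ We show that $s$ can be increased by $1/2,$ which will finish the proof. Fix a small $\delta>0.$ Let $J$ run through convolutions in $t$ with real functions from $C_0^\infty(-\delta/2,\delta/2),$ whose symbols are bounded in $S^{s-1/2}$ and converge pointwise to an elliptic symbol of this order. Put $z=Jw.$ This is a smooth solution, since ${\rm WF}(u)$ avoids $\mu=0.$ It satisfies (\ref{9}) for $t<\phi-\delta/2$ with a remainder bounded in $C^\infty.$ Its boundary value is bounded in $H^{1/2}_{loc}$ there. All bounds below are uniform in $J.$

Let $\varrho=\exp(1/(t-\phi+\delta))$ for $t<\phi-\delta,$ and $\varrho=0$ otherwise. Then $\varrho_t\le0,$ and $\varrho+|\nabla\varrho|\le C|\varrho_t|$ on ${\rm supp}\,z.$ Put ${\cal E}=(nz_t^2+|\nabla z|^2)/2.$ Multiplying the wave equation by $\varrho z_t$ and integrating, we get
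$$
\int_{{\mathbb R}\times D}|\varrho_t|\big({\cal E}+z_t\nabla\phi\cdot\nabla z\big)=\int_\Sigma\varrho z_t\,\partial_\nu z.
$$
The right-hand side is bounded. Indeed, $\partial_t\varrho Q$ has a purely imaginary principal symbol, so its symmetric part has order one. In the collar, the bracket on the left is at least a positive multiple of ${\cal E},$ and outside the collar it is bounded. Thus $\int|\varrho_t|{\cal E}\le C.$

Now multiply the equation by $\varrho Xz,$ where $X$ is a smooth vector field equal to $\nu$ on $\Gamma.$ Integration by parts (Rellich's identity) gives
$$
\int_\Sigma\varrho\big((\partial_\nu z)^2+nz_t^2-|\nabla_\Gamma z|^2\big)\le C\int_{{\mathbb R}\times D}|\varrho_t|{\cal E}\le C.
$$
By (\ref{9}), up to bounded terms, the left-hand side is a quadratic form in $z|_\Sigma$ whose principal symbol near $\Omega_2$ is
$$
\varrho\big(|\xi|^2-\mu^2+n\mu^2-|\xi|^2\big)=\varrho m\mu^2.
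$$
Its first-order part is bounded. Therefore $\int_\Sigma\varrho mz_t^2\le C.$ Since $m>0,$ $\delta$ is arbitrary and $\mu\ne0$ on ${\rm WF}(u),$ passing to the limit in $J$ gives $u\in H_{loc}^{s+1/2}$ in $\Sigma\cap\{t<\phi\}.$ $\hfill\Box$

\medskip
Lemma~4 together with (P3), (P4) and (\ref{8}) yields the following statement.

\medskip
{\bf Corollary 1. }{\it Let $n>1.$ The $n$-glancing set has a neighborhood $V$ such that each triple of $W(G)$ with $t\le1$ and an end in $V$ is trivial, a chain of $n$-chords, or $n$-gliding. Near every sufficiently short $n$-chord, $G\equiv-\lambda PQ_n'U_nP.$}

\medskip
We can now prove the main result of this section.

\medskip
{\bf Lemma 5. }{\it If $T_n\not\equiv T_{\tilde n}$ on $\Gamma\times\Gamma,$ then at some pair $x\ne y$ the distribution $F$ has one of the fronts $2T_n,$ $2T_{\tilde n},$ $T_1+T_n,$ $T_1+T_{\tilde n}.$}

\medskip
{\it Proof.} We interchange $n$ and $\tilde n$ whenever necessary.

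\smallskip
{\it Case 1: at least one of the indices is less than one.} We may assume that $n<1$ and $T_n(x,y)<T_{\tilde c}(x,y)$ for some pair, where $\tilde c=\min\{1,\tilde n\}.$ By Lemma~1, $\tilde G*\tilde G$ vanishes near $(2T_n(x,y),x,y).$ By Lemmas~1 and~3, $G*G$ has the front $2T_n$ at $(x,y).$

\smallskip
{\it Case 2: $n,\tilde n>1,$ and $T_n\not\equiv T_{\tilde n}$ in every neighborhood of the diagonal of $\Gamma\times\Gamma.$} If $n=\tilde n$ on $\Gamma,$ take a very short $n$-chord $\theta$ over a pair with $T_n<T_{\tilde n}.$ Otherwise take a very short $n$-chord $\theta$ near a boundary point where $n>\tilde n.$ Let $(y,\eta)$ be its initial end, so that $|\eta|^2$ is close to $n(y).$

Suppose that $\theta+\theta$ is the sum of two triples of $W(G),$ with covectors $\eta_1,\eta_2$ at $y.$ Since $\eta_1+\eta_2=2\eta$ and $|\eta_j|^2\le n(y),$ both covectors lie in $V.$ By Corollary~1, both durations are at least $T_n(x,y).$ Hence they equal $T_n(x,y),$ and both triples are $\theta.$ So $G*G$ has the front $2T_n.$

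No such representation exists for $\tilde G.$ In the first situation both durations would exceed $T_n(x,y).$ In the second, $|\eta_j|^2\le\tilde n(y)<|\eta|^2.$ Thus $F$ has the front $2T_n.$

\smallskip
{\it Case 3: $n,\tilde n>1,$ and $T_n=T_{\tilde n}$ near the diagonal of $\Gamma\times\Gamma.$} Then $n-\tilde n$ vanishes on $\Gamma$ to infinite order. Otherwise, consider its lowest normal derivative that is not identically zero on $\Gamma.$ Near a point where this derivative is nonzero, $n-\tilde n$ has a strict sign in $D,$ so the short travel times there differ.

Hence $n$ and $\tilde n$ have the same $m|_\Gamma,$ $Q_n,$ $Q_n',$ $P,$ $T_n^\Gamma,$ glancing set and short chords. Put $S=G+\tilde G$ and $E=G-\tilde G.$ By (\ref{4}) and (\ref{7}),
\begin{equation}\label{10}
F=m(x)m(y)\,S*E,\qquad \lambda E=G(\Lambda_{\tilde n}-\Lambda_n)\tilde G.
\end{equation}
By Lemma~3, $S$ has the front $T_1=|x-y|$ at every pair.

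Let ${\cal W}=W(U_{\tilde n}-U_n).$ This is a relatively closed set of $n$- and $\tilde n$-chords, and it is nonempty because $T_n\not\equiv T_{\tilde n}.$ Call $\theta\in{\cal W}$ {\it regular} if near $\theta$ the kernel $U_{\tilde n}-U_n$ has the front $T_n$ or $T_{\tilde n}.$ Regular chords form an open dense subset of ${\cal W}.$ Indeed, a chord of only one of the two metrics is regular. If $\theta$ is not a limit of such chords, then the two families coincide near $\theta.$ There $U_{\tilde n}-U_n$ is given by a classical symbol, whose expansion does not vanish in any neighborhood of $\theta.$ In a given neighborhood, take the first term that is not identically zero, and a point where it is nonzero.

From now on, chains may contain $1$-, $n$- and $\tilde n$-chords. By (P1), (P2) and the identity
$$
U_{\tilde n}^j-U_n^j=\sum_{l=0}^{j-1}U_{\tilde n}^l(U_{\tilde n}-U_n)U_n^{j-1-l},
$$
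every triple of $W(\Lambda_{\tilde n}-\Lambda_n)$ is either $n$-gliding or a chain with a link in ${\cal W}.$ According to (\ref{10}), each triple of $W(E)$ factors into three triples. If the middle factor is $n$-gliding, then by Lemma~4 so are the other two and the composition.

We look for a regular $\theta\in{\cal W}$ with two properties:

\smallskip
(a) In every such factorization of $\theta$ the outer factors are trivial, and $\theta$ is not a chain of two or more links with a link in ${\cal W}.$

(b) The sum of $\theta$ and the $1$-chord over the same pair has no other representation as a sum of triples of $W(E)$ and $W(S).$

\smallskip
\noindent By (a), $E\equiv\lambda PQ_n'(U_{\tilde n}-U_n)P$ near $\theta.$ Then, by (b), $F$ has the front $T_1+T_n$ or $T_1+T_{\tilde n}.$ Note that in any representation in (b) the triple of $W(S)$ has duration at least $|x-y|.$ So the triple of $W(E)$ lasts no longer than $\theta.$

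Suppose first that ${\cal W}$ contains arbitrarily short chords. Take a very short regular $\theta.$ Consider a triple of $W(E)$ over the same pair that lasts no longer than $\theta.$ Its middle factor has ends close to the $n$-glancing set. By Corollary~1 for $n$ and $\tilde n,$ either all three factors are $n$-gliding, or together they form a chain of short chords, which are $n$-chords. The duration then exceeds $T_n(x,y)$ unless this chain has the single link $\theta.$ This proves (a) and (b).

In the remaining situation ${\cal W}$ is compact. Define the {\it delay} of a triple as $t-|x-y|.$ It is nonnegative for all triples under consideration, and the delay of a composition is at least the sum of the delays. Let $\delta_*$ be the least delay on ${\cal W}.$ Take $\varepsilon$ from Lemma~3, applied to $G,$ $\tilde G$ and the pairs lying under ${\cal W}.$

Every $\theta\in{\cal W}$ with delay less than $\delta_*+\varepsilon$ satisfies (b). Indeed, the triple of $W(E)$ in any representation has duration less than $T_n^\Gamma(x,y).$ So its middle factor is not gliding, and its delay is at least $\delta_*.$ Then the triple of $W(S)$ has delay less than $\varepsilon,$ and it is the $1$-chord by Lemma~3.

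To achieve (a), call $\theta=(t,\zeta,\zeta')\in{\cal W}$ {\it clean} if no chain of duration at most $t$ that ends at $\zeta$ or starts at $\zeta'$ meets a glancing covector. The glancing sets are hypersurfaces, and there are countably many compositions of billiard maps. Hence almost every regular chord is clean. Choose a clean $\theta$ with delay less than $\delta_*+\varepsilon.$

For a clean chord, the chains just mentioned are finite in number. Otherwise K\"onig's lemma would give an infinite chain of finite duration. Its links become short, and the two glancing sets are disjoint. So its tail consists only of $1$-chords or only of $n$-chords, contrary to (P3). By (P4), every factorization of a clean chord is therefore a chain with a link in ${\cal W}.$

Call $\theta'\in{\cal W}$ a {\it predecessor} of $\theta$ if $\theta$ is a chain of two or more links, one of which is $\theta'.$ Our $\theta$ has finitely many predecessors. They are clean and have no larger delay. If there are any, replace $\theta$ by a predecessor of least duration, which itself has none. Being clean and having no predecessors persists for nearby points of ${\cal W}.$ Indeed, the finitely many chains involved vary continuously, no new ones appear, and ${\cal W}$ is closed. So we may take $\theta$ regular, still with delay less than $\delta_*+\varepsilon.$ It satisfies (a) and (b). $\hfill\Box$\\

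\noindent{\large\bf 4. Proof of Theorem 2}\\

Call a closed set ${\cal A}\subset C^\infty({\mathbb S})$ {\it thin} if, for every neighborhood ${\cal O}$ of zero and every $\delta>0,$ there is a probability measure with compact support in ${\cal O}$ that gives mass at most $\delta$ to each translate of ${\cal A}.$ A thin set clearly has no interior points. It is also Haar null. Indeed, take such measures for $\delta=1/j$ and the balls of radius $2^{-j}$ in a complete invariant metric, and form their infinite convolution.

Let ${\mathfrak E}_M$ be the set of $f\in{\mathfrak D}$ for which the conclusion of Theorem~2 fails. For each such $f,$ fix a pair $n\ne\tilde n$ that violates it. By Theorem~1 and Lemma~5, the corresponding $F$ has a front $\psi$ on an open set of pairs. We split ${\mathfrak E}_M$ into countably many sets with thin closures. The boundary $\Gamma$ is identified with ${\mathbb S}$ by the radial projection.

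\smallskip
{\it Step 1: degenerate fronts.} Suppose that at each of these pairs $\nabla_x\psi=0$ or $\nabla_y\psi=0.$ Then one of the gradients vanishes on an open set. Since $\psi$ is symmetric, a piece of $\Gamma$ lies in a level set of $\psi(\cdot,y)$ for some $y$ outside this piece. The normal derivative of $\psi(\cdot,y)$ is positive there, and hence so is the radial one.

The derivatives of $T_n(\cdot,y)$ are bounded in terms of the derivatives of $n,$ a lower bound for $n,$ two-sided bounds for the length of the geodesic, and the norm of the inverse differential of $\exp_y.$ Implicit differentiation therefore gives
\begin{equation}\label{11}
\|f\|_{C^j(\Xi)}\le M_j',\qquad j\ge0.
\end{equation}
Here $\Xi$ is a cap from a fixed countable family. The sequence $M'$ depends only on $M$ and on one integer that bounds the finitely many quantities involved.

Each of these countably many conditions (\ref{11}) defines a thin set. Indeed, given ${\cal O}$ and $p\in{\mathbb N},$ take a small, rapidly oscillating $g$ such that $g,2g,\ldots,pg\in{\cal O}$ and $\|g\|_{C^j(\Xi)}>2M_j'$ for some $j.$ A translate of the set (\ref{11}) contains at most one of these $p$ functions, so the uniform measure on them works.

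From now on we may assume that $F$ has the front $\psi$ at a pair $(x_0,y_0)$ with
$$
t_0:=\psi>0,\qquad \xi_0:=\nabla_x\psi\ne0,\qquad \eta_0:=\nabla_y\psi\ne0.
$$
We use two coordinate patches on ${\mathbb S}$ around $x_0$ and $y_0,$ with disjoint closures, taken from a fixed countable family.

\smallskip
{\it Step 2: spectral functionals.} Extend $n$ and $\tilde n$ to ${\mathbb R}^d$ by Stein's operator \cite[Chapter~VI]{St}. Its norm in each $C^j$ is bounded uniformly over convex domains with $1/L\le f\le L.$ Write $Z(\lambda;f',n')$ for the function (\ref{3}) of the problem ${\cal T}(D_{f'},n').$ Fix an integer $\tau$ exceeding the numbers $\tau_0$ of Lemma~1 for $n$ and $\tilde n.$ Fix also $\chi\in C_0^\infty({\mathbb R})$ with $0\le\chi\le1$ and $\chi=1$ near zero. For large $\omega$ put
$$
N=\lfloor\omega^{1/8}\rfloor,\qquad \omega_j=\omega+j\omega^{3/4},\quad 1\le j\le N,
$$
and, with $k=\mu+i\tau,$
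$$
\Phi_p(f',n',\tilde n')=\int\chi\Big(\frac{\mu-\omega_p}{\omega^{1/2}}\Big)e^{-i\mu t_0}\big(Z(k^2;f',n')-Z(k^2;f',\tilde n')\big)\,d\mu,\quad 1\le p\le N.
$$
For some $L$ and all large $\omega,$ these functionals have the following property.

\smallskip
(I) In the ball $\|f'-f\|_{C^4}+\|n'-n\|_{C^6}+\|\tilde n'-\tilde n\|_{C^6}<\omega^{-L},$ the functionals $\Phi_p$ are defined and have Lipschitz constants at most $\omega^L.$ Their third derivatives in $f'$ have norms at most $\omega^L.$ The norms of the indices are taken over $\{|x|\le2L\}.$

\smallskip
To see this, pull the operator back to $D_f$ by the map
$$
x\mapsto x+\beta(|x|)\,(f'-f)\Big(\frac x{|x|}\Big)\frac x{|x|},
$$
where $\beta$ is smooth, vanishes near zero and equals one for $|x|\ge\frac12\min f.$ The resulting operator ${\cal H}_1\to{\cal H}$ is three times differentiable in $f'$ and Lipschitz in $n'$ in these norms. By Lemma~1 and the Neumann series, its resolvent stays polynomially bounded in a polynomially small ball for $|k|\le2\omega.$ H\"older's inequality for Schatten norms now gives (I).

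Let $B_p$ be the second derivative of $\Phi_p$ in $f'$ at $(f,n,\tilde n),$ extended to a complex bilinear form. Let $q=(x_1,y_1,\xi_1,\eta_1)$ be a point of the lattice $\omega^{-1}{\mathbb Z}^{4(d-1)}$ nearest to $(x_0,y_0,\xi_0,\eta_0).$ Put
$$
e_j(x)=\chi(\omega^{2/3}|x-x_1|)e^{-i\omega_j\xi_1\cdot(x-x_1)},\qquad
e_j'(y)=\chi(\omega^{2/3}|y-y_1|)e^{-i\omega_j\eta_1\cdot(y-y_1)}.
$$
After increasing $L,$ we have a second property for all large $\omega.$

\smallskip
(II) The functions $e_j,e_j'$ are supported in the two patches. Moreover, $|B_p(e_p,e_p')|\ge\omega^{-L},$ while $|B_p(e_j,e_l')|\le\omega^{-L-3}$ unless $j=l=p.$

\smallskip
Indeed, by Lemma~2, the mixed second derivative of $Z-\tilde Z$ has the kernel obtained from the transform of $F$ by applying $(k^{-1}\partial_k)^d$ and multiplying by a smooth positive function. In the time variable, $\partial_k$ is the multiplication by $it,$ and $k^{-1}$ is an integration. Since $t_0\ne0,$ these operations preserve the front $\psi,$ and so does the multiplication by $e^{-\tau t}.$

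The number $B_p(e_j,e_l')$ is the pairing of the resulting tempered distribution with a wave packet. As $\omega\to\infty,$ these packets concentrate, uniformly in $p,j,l,$ at the single ray through $(t_0,x_0,y_0;-1,\xi_0,\eta_0).$ Hence, up to $O(\omega^{-\infty}),$
$$
B_p(e_j,e_l')=\iiint\chi\Big(\frac{\mu-\omega_p}{\omega^{1/2}}\Big)e^{i\mu(\psi(x,y)-t_0)}a(x,y,\mu)\,e_j(x)\,e_l'(y)\,dx\,dy\,d\mu,
$$
where $a$ is a classical symbol with nonvanishing leading coefficient.

If $j=l=p,$ the total phase is constant up to $O(\omega^{-1/6})$ on the support. This gives the lower bound. If $j\ne p,$ the gradient of the phase in the variable $\omega^{2/3}(x-x_1)$ equals
$$
\omega^{-2/3}\big((\omega_p-\omega_j)\xi_1+O(\omega^{1/2})\big).
$$
Its length is at least $|\xi_0|\omega^{1/12}/2,$ and the higher derivatives of the phase are bounded. Integration by parts gives $O(\omega^{-\infty}).$ The case $l\ne p$ is the same. This proves (II).

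\smallskip
{\it Step 3: counting the indices.} Fix two patches and integers $\tau,L,\omega_*.$ Let ${\cal A}$ be the set of $f\in{\mathfrak E}_M$ with these patches and this $\tau$ for which:
\begin{itemize}
\item $1/L\le f\le L,$ $t_0\ge1/L$ and $|(x_0,y_0,\xi_0,\eta_0)|\le L;$
\item the norms of $n$ and $\tilde n$ in $C^j(\overline D_f)$ do not exceed $LM_j$ for all $j;$
\item the two spectra differ by at most $L$ terms, each of modulus at most $L;$
\item (I) and (II) hold for all $\omega\ge\omega_*.$
\end{itemize}
Countably many such sets cover what remains of ${\mathfrak E}_M.$ So it suffices to prove that $\overline{\cal A}$ is thin. All constants below are uniform over ${\cal A}.$

A given neighborhood ${\cal O}$ contains a ball of some norm $C^r.$ Fix
$$
\kappa>\max\{2L+18,\ 4d+r+2\},\qquad \varepsilon=\omega^{-\kappa}.
$$
By the Kolmogorov--Tikhomirov estimate \cite{KT}, a bounded subset of $C^s$ on a ball in ${\mathbb R}^d$ is covered by $\exp(C\delta^{-d/(s-6)})$ sets of $C^6$-diameter $\delta.$ Our extended indices are uniformly bounded in $C^s$ for every $s.$ Take $\delta=\varepsilon^3$ and $s$ so large that $3\kappa d/(s-6)<1/16.$ The point $q$ takes at most $\omega^{4d}$ values. Thus, for large $\omega,$ the set ${\cal A}$ splits into at most
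\begin{equation}\label{12}
\omega^{4d}\exp(\omega^{1/16})
\end{equation}
{\it cells}. Within one cell, $q$ is constant, and each of $n,\tilde n$ varies by at most $\varepsilon^3$ in $C^6.$

\smallskip
{\it Step 4: a random perturbation.} Fix a cell ${\cal C}$ and any $f_0\in C^\infty({\mathbb S}).$ Let $z_j,z_j'$ be independent standard complex Gaussian variables, and put
$$
g=\varepsilon\,{\rm Re}\sum_{j=1}^Nz_je_j,\qquad h=\varepsilon\,{\rm Re}\sum_{j=1}^Nz_j'e_j'.
$$
Let ${\cal B}$ be the event that all $|z_j|,|z_j'|\le\omega.$ Its complement has probability at most $2Ne^{-\omega^2}.$ On ${\cal B},$ the $C^4$-norms of $g$ and $h$ do not exceed $\varepsilon\omega^6.$ We claim that, for large $\omega,$
\begin{equation}\label{13}
\alpha:={\mathbb P}\big({\cal B}\cap\{f_0+g+h\in\overline{\cal C}\}\big)\le2e^{-c_0N}
\end{equation}
with an absolute constant $c_0>0.$

We may assume $\alpha>0.$ Then there is $f\in{\cal C}$ with $\|f-f_0\|_{C^4}\le3\varepsilon\omega^6.$ Take $n,\tilde n,\Phi_p,B_p$ belonging to this $f.$ Let $f'\in{\cal C}$ have the pair $n',\tilde n'$ and satisfy $\|f'-f\|_{C^4}<\omega^{-L}/2.$ By (\ref{3}), the difference $Z(k^2;f',n')-Z(k^2;f',\tilde n')$ is a sum of at most $L$ terms $\pm(\lambda_j-k^2)^{-d}$ with $|\lambda_j|\le L.$ Since $t_0\ge1/L,$ integration by parts in $\mu$ gives $|\Phi_p(f',n',\tilde n')|\le\varepsilon^3$ for large $\omega.$ By (I),
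\begin{equation}\label{14}
|\Phi_p(f',n,\tilde n)|\le3\omega^L\varepsilon^3,\qquad 1\le p\le N.
\end{equation}
By continuity, this also holds for $f'\in\overline{\cal C}$ in the same ball.

We use the following decoupling inequality, which results from applying the Cauchy--Schwarz inequality twice. Let $X,Y$ be independent, and let $X^*,Y^*$ be independent copies of them. If $(X,Y)$ lies in a set with probability $a,$ then all four points $(X,Y),$ $(X^*,Y),$ $(X,Y^*),$ $(X^*,Y^*)$ lie in it with probability at least $a^4.$

Apply it first to the event in (\ref{13}). Form the alternating sum of the values of $\Phi_p(\cdot,n,\tilde n)$ at the four points. By Taylor's formula at $f$ and (I), it equals
$$
B_p(g-g^*,h-h^*)+O(\omega^{L+18}\varepsilon^3).
$$
The pair $(g-g^*,h-h^*)$ is distributed as $\sqrt2(g,h).$ So (\ref{14}) gives
$$
{\mathbb P}\big(\max_p|B_p(g,h)|\le\delta_1\big)\ge\alpha^4,\qquad \delta_1=C\omega^{L+18}\varepsilon^3.
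$$
A second application, together with bilinearity, gives
$$
{\mathbb P}\big(\max_p|B_p(g+ig^*,h+ih^*)|\le4\delta_1\big)\ge\alpha^{16}.
$$
Here
$$
g+ig^*=\frac\varepsilon2\sum_j(z_j+iz_j^*)e_j+\frac\varepsilon2\sum_j\overline{(z_j-iz_j^*)e_j},
$$
and the two sums are independent. The same is true for $h+ih^*.$ Fix the second sums, apply the decoupling inequality to the first sums, and average using Jensen's inequality. The second sums cancel in the differences, and we arrive at
\begin{equation}\label{15}
{\mathbb P}\Big(\max_p\Big|\sum_{j,l}z_jz_l'B_p(e_j,e_l')\Big|\le16\delta_1\varepsilon^{-2}\Big)\ge\alpha^{64}.
\end{equation}

By the choice of $\kappa,$ we have $16\delta_1\varepsilon^{-2}\le\omega^{-L}/2.$ By (II), on ${\cal B}$ the terms with $(j,l)\ne(p,p)$ contribute at most $N^2\omega^{-L-1}\le\omega^{-L}/2.$ Thus, on ${\cal B},$ the event in (\ref{15}) implies $|z_pz_p'|\le1$ for every $p.$ These $N$ events are independent and have the same probability $p_0<1.$ Hence $\alpha^{64}\le p_0^N+2Ne^{-\omega^2},$ which proves (\ref{13}).

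Finally, let ${\mathfrak m}_q$ be the law of $g+h$ conditioned on ${\cal B}.$ It depends on the cell only through $q.$ By (\ref{13}), it gives mass at most $4e^{-c_0N}$ to every translate of $\overline{\cal C}.$ This property survives convolution with any probability measure.

Let ${\mathfrak m}$ be the convolution of the measures ${\mathfrak m}_q$ over all values of $q$ that occur. Its support is compact and consists of functions with $C^r$-norm $O(\varepsilon\omega^{4d+r+2}).$ So the support lies in ${\cal O}$ for large $\omega.$ The closures of the cells cover $\overline{\cal A}.$ By (\ref{12}), every translate of $\overline{\cal A}$ has ${\mathfrak m}$-measure at most
$$
4\omega^{4d}\exp\big(\omega^{1/16}-c_0\lfloor\omega^{1/8}\rfloor\big)\to0,\qquad \omega\to\infty.
$$
Thus $\overline{\cal A}$ is thin, and ${\mathfrak E}_M$ is negligible. $\hfill\Box$\\

\noindent{\large\bf Appendix A}\\

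The examples below show what Theorem~2 covers and why it must exclude some domains. In all of them $D=D_f,$ $f\in{\mathfrak D}.$

\medskip
{\bf Example A1.} Positive constants are simple, and simplicity is stable under $C^3$-small perturbations. Take $M_j=\exp(j^2)$ and a positive constant $n_0\ne1.$ Then, for almost every $D,$ the spectrum distinguishes all indices $n_0+\varphi$ with $C^3$-small Gevrey functions $\varphi$ compactly supported in $D.$ Such inclusions may be arbitrary in number and position.

\medskip
{\bf Example A2.} Admissible indices need not be close to constants. Let $\log n$ be convex and $\partial_\nu n\ge0$ on $\Gamma.$ Then the metric $n|dx|^2$ has nonpositive sectional curvature, and $\Gamma$ is strictly convex in it. Hence $n$ is simple. It is admissible as soon as it omits the value one.

\medskip
{\bf Example A3.} Let an isometry $O\ne{\rm id}$ of ${\mathbb R}^d$ map $D$ onto itself. Then ${\cal T}(D,n)$ and ${\cal T}(D,n\circ O)$ have the same spectrum. For $n(x)=2+a\cdot x$ with a suitable small vector $a,$ these two indices are different, admissible and belong to every class $C_M.$ So each symmetric domain lies in every ${\mathfrak E}_M.$\\

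\noindent{\large\bf Appendix B}\\

The same method recovers the density of a membrane from its Dirichlet spectrum. Let ${\cal D}(D,n)$ be the problem
$$
-\Delta u=\lambda nu\ \ \mbox{in }D,\qquad u|_\Gamma=0.
$$
The condition $n\ne1$ is not needed here.

\medskip
{\bf Theorem B1. }{\it For every sequence $M$ and every $f\in{\mathfrak D}$ outside a negligible set depending only on $M,$ the following holds. If $n,\tilde n\in C_M(\overline D_f)$ are simple, and the spectra of ${\cal D}(D_f,n)$ and ${\cal D}(D_f,\tilde n)$ coincide after deleting finitely many terms from each, then $n=\tilde n.$}

\medskip
{\it Proof.} Take $A=-n^{-1}\Delta,$ ${\cal H}=L_2(D)$ and ${\cal H}_1=H^2(D)\cap H_0^1(D).$ Formula (\ref{3}) remains valid, and Lemma~1(i) follows from self-adjointness with the weight $n.$

In the proof of Lemma~2, let $\gamma u=u|_\Gamma,$ and let $\Pi$ solve the Dirichlet problem. If $u=0$ on $\Gamma$ near ${\rm supp}\,Y,$ then $\gamma Yu=Y_\nu\partial_\nu u.$ The same computation gives (\ref{5}) with $m(x)m(y)G^2$ replaced by the square of the kernel of $\Lambda_n.$ So (\ref{7}) becomes
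$$
F=\Lambda_n*\Lambda_n-\Lambda_{\tilde n}*\Lambda_{\tilde n}.
$$
If $n\ne\tilde n,$ then by Theorem~1 we may assume that $T_n<T_{\tilde n}$ at some pair. By (P1) and (P2), $F$ has the front $2T_n$ there. Section~4 now applies without change. $\hfill\Box$

\medskip
{\bf Remark B1.} For $d=2,$ the class $C_M$ in Theorem~B1 cannot be replaced by all of $C^\infty,$ whatever the domain. Indeed, let $\varphi$ be a conformal automorphism of $D$ that is not a rigid motion. It is smooth up to $\Gamma.$ The densities $1$ and $|\varphi'|^2$ are different, simple and have the same Dirichlet spectrum. We do not know whether the exceptional set in Theorem~2 can be chosen independently of $M.$

\end{document}
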